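\documentclass[12pt,reqno,oneside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}

\title[On Pólya's conjecture for convex domains]{On Pólya's conjecture for convex domains and the minimisation of Dirichlet eigenvalues under volume constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in each dimension $d\geq2$ there is an index $k_d$ such that the $k$-th Dirichlet eigenvalue of every bounded convex domain in $\R^d$ satisfies Pólya's conjecture whenever $k\geq k_d$. The conjecture holds for all $k$ on convex cylinders, and on all convex domains outside a family which is compact up to similarity. The main step is to extend the Berezin--Li--Yau inequality on convex domains to Riesz means of order $1/2$, which verifies a hypothesis of Frank and Larson. We apply these results to the minimisation of eigenvalues under volume constraint.
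\end{abstract}

\maketitle

\section{Introduction}

Let $\O_d$ be the collection of non-empty bounded open convex subsets of $\R^d$. For $\Omega\in\O_d$ we write $|\Omega|$, $|\partial\Omega|$ and $r(\Omega)$ for the volume, perimeter and inradius,
\[
0<\lambda_1(\Omega)<\lambda_2(\Omega)\leq\lambda_3(\Omega)\leq\cdots
\]
for the Dirichlet eigenvalues of the Laplacian, and $\cN_\Omega(\alpha):=\#\{k:\lambda_k(\Omega)\leq\alpha\}$. With $\omega_d$ the volume of the unit ball, set
\[
\nu_k:=2\pi\Big(\frac{k}{\omega_d}\Big)^{1/d},\qquad
L_{\gamma,d}:=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)},
\]
so that $L_{0,d}\nu_k^d=k$. Weyl's law states that $\sqrt{\lambda_k(\Omega)}\sim\nu_k|\Omega|^{-1/d}$, and Pólya's conjecture states that
\begin{equation}\label{eq:polya}
\sqrt{\lambda_k(\Omega)}\geq\nu_k|\Omega|^{-1/d}\qquad\text{for all }k\geq1.
\end{equation}

Convex minimisers of $\lambda_k$ under perimeter or diameter constraint converge to a ball as $k\to+\infty$ \cite{BF,vdB}. Farrington \cite{Far} obtained Neumann analogues, showed that Weyl's law persists along sequences of convex domains which do not degenerate too quickly, and drew a connection with \eqref{eq:polya}. Under those constraints the leading Weyl term selects the ball. Under volume constraint it selects nothing. One then needs a lower bound for $\lambda_k$ which has the sharp leading term, sees the perimeter, and holds for all convex domains, however degenerate. In this paper we prove such a bound.

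Inequality \eqref{eq:polya} is known for tiling domains \cite{Pol}, balls \cite{FLPS}, spherical shells \cite{Li} and certain products \cite{Lap,HW}. In the plane there has been a recent breakthrough, by a method based on complex derivatives.

\begin{thm}[{Tang and Wang \cite{TW}}]\label{thm:TW}
Every bounded simply connected domain in $\R^2$ satisfies \eqref{eq:polya}, with strict inequality.
\end{thm}

For general convex domains in dimension $d\geq3$ much less is known. The Berezin--Li--Yau inequality \cite{Ber,LY} gives \eqref{eq:polya} up to a constant factor, see also \cite{WX}. Jiang and Lin \cite{JL} obtain it up to a factor $1-\eps$ above a threshold depending on $\eps$ and $\Omega$. Our main result has no loss, and its threshold does not depend on the domain.

\begin{thm}\label{thm:main}
For any $d\geq2$ there exist $k_d\in\mathbb N$ and $c_d>0$ such that
\begin{equation}\label{eq:main}
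\sqrt{\lambda_k(\Omega)}\geq\frac{\nu_k}{|\Omega|^{1/d}}+c_d\frac{|\partial\Omega|}{|\Omega|}
\qquad\text{for all }\Omega\in\O_d\text{ and all }k\geq k_d.
\end{equation}
Moreover, there exists $D_d>0$ such that \eqref{eq:polya} holds for all $k\geq1$ whenever $\Omega\in\O_d$ and $\diam(\Omega)\geq D_d\,r(\Omega)$.
\end{thm}

The cube shows that the second term in \eqref{eq:main} has the optimal order in $k$. The principal obstacle to Theorem \ref{thm:main} comes from needle-shaped domains, whose counting functions are governed by Riesz means of order $1/2$ of their cross-sections. Frank and Larson \cite[Prop.~6.1]{FL26} showed that \eqref{eq:polya} can hold uniformly over $\O_d$ as $k\to+\infty$, even to leading order, only if these Riesz means obey the semiclassical inequality on $\O_{d-1}$. That inequality is classical for orders $\gamma\geq1$ \cite{Ber,LY}. For convex domains it is proved in \cite{FL26} for some unspecified $\gamma<1$ depending on the dimension. We reach the required order.

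\begin{thm}\label{thm:riesz}
For any $d\geq1$, $\gamma\geq1/2$, $\Omega\in\O_d$ and $\alpha>0$,
\[
\sum_{k\geq1}\big(\alpha-\lambda_k(\Omega)\big)_+^{\gamma}<L_{\gamma,d}|\Omega|\alpha^{\gamma+d/2}.
\]
Consequently, every cylinder $\Omega\times(0,a)\subset\R^{d+1}$ satisfies \eqref{eq:polya} for all $k\geq1$.
\end{thm}

Theorem \ref{thm:riesz} supplies the Dirichlet hypothesis of \cite[Thm.~1.3]{FLs}. Hence convex maximisers of Dirichlet Riesz means of \emph{any} positive order, under volume constraint, converge to a ball in every dimension. For the eigenvalues themselves, consider for $k\geq1$ and $m\geq0$ the problem
\begin{equation}\label{prob:vol}
\inf\{\lambda_k(\Omega)+\cdots+\lambda_{k+m}(\Omega):\Omega\in\O_d,\ |\Omega|=1\}.
\end{equation}

\begin{thm}\label{thm:opt}
Let $d\geq2$.
\begin{itemize}
\item[(i)] For $k\geq k_d$ and $m\geq0$, the diameter of any minimiser to \eqref{prob:vol} is bounded in terms of $d$ alone. When $m=0$, the minimum $\lambda_k^*$ satisfies $c_d\leq\sqrt{\lambda_k^*}-\nu_k\leq\pi\sqrt d$.
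\item[(ii)] If $m=m_k$ with $m_k/k^{1-1/d}\to+\infty$, then any sequence of minimisers Hausdorff converges, up to translations, to the ball of unit volume as $k\to+\infty$.
\end{itemize}
\end{thm}

\begin{rem}
We do not settle \eqref{eq:polya} for convex domains completely. The indices $k<k_d$ remain open for domains with $\diam(\Omega)<D_d\,r(\Omega)$ when $d\geq3$. Our $k_d$ is not explicit, as one step uses compactness.
\end{rem}

\textbf{Plan of the paper:} In Section \ref{sec:riesz}, we prove Theorem \ref{thm:riesz}. In Section \ref{sec:count}, we bound the counting function when the inradius is large compared with the wavelength. Theorems \ref{thm:main} and \ref{thm:opt} are deduced in Section \ref{sec:proofs}, and Appendix \ref{sec:app} contains an open question. Throughout, $c$ and $C$ are positive constants depending only on $d$, which may change from line to line.

\section{Bounding Riesz means of order one half}\label{sec:riesz}

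In the spirit of Laptev and Weidl \cite{LW}, we regard the Laplacian as a one-dimensional operator with a matrix potential. For general potentials the sharp constant at order $1/2$ is twice the semiclassical one \cite{HLT}. We show that this factor disappears when the potential is monotone, and then produce a monotone potential using polar coordinates centred on the boundary.

\subsection{A trace inequality for monotone potentials}

Our first lemma is the usual mechanism behind trace formulae such as those in \cite{ZF}.

\begin{lemma}\label{lem:jost}
Let $J$ be an entire square matrix function which is bounded on $\{\operatorname{Re}t\geq0\}$ and has norm at most $1$ on the imaginary axis. Suppose that $J(t)=I-Q/(2t)+o(1/t)$ as $t\to+\infty$, with $Q$ Hermitian. Then
\[
\sum_{t>0}t\,\dim\ker J(t)\leq\tfrac14\Tr Q.
\]
\end{lemma}

\begin{proof}
The function $\det J$ vanishes at $t$ to order at least $\dim\ker J(t)$. For any finite list $t_j$ of its positive zeros, with multiplicity, the Phragmén--Lindelöf principle gives $|\det J(t)|\leq\prod_j|t-t_j|/|t+t_j|$ in the right half-plane. Now compare the coefficients of $1/t$ as $t\to+\infty$.
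\end{proof}

\begin{prop}\label{prop:mono}
Let $R_1,\dots,R_N>0$. Let $M(r)$, $r\in\R$, be a locally Lipschitz, non-decreasing family of Hermitian $N\times N$ matrices vanishing for $r\leq0$. Let $-t_j^2$, with $t_j>0$, be the negative eigenvalues of the form
\[
\int_\R\big(|v'|^2-\langle v,Mv\rangle\big)\,dr,\qquad v\in\bigoplus_{i=1}^NH_0^1(-\infty,R_i),
\]
where each component is extended by zero. Then
\[
\sum_jt_j\leq\frac14\sum_{i=1}^N\int_0^{R_i}M_{ii}(r)\,dr.
\]
\end{prop}

\begin{proof}
For $t\in\mathbb C$ and $\zeta\in\mathbb C^N$, let $v$ be the continuous solution of
\[
v_i''=t^2v_i-(Mv)_i\ \ (r<R_i),\qquad v_i=0\ \ (r\geq R_i),\qquad v_i'(R_i-)=-e^{-tR_i}\zeta_i,
\]
and define $J(t)\zeta:=tv(0)-v'(0)$. An eigenfunction with eigenvalue $-t^2$, $t>0$, is such a solution and equals $e^{tr}v(0)$ for $r\leq0$. Hence the multiplicity is at most $\dim\ker J(t)$.

Put $w=e^{tr}v$ and $g(s)=(1-e^{-2ts})/(2t)$. For $r<R_i$, variation of constants gives
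\begin{gather*}
w_i(r)=g(R_i-r)\zeta_i-\int_r^{R_i}g(s-r)(Mw)_i(s)\,ds,\\
(J(t)\zeta)_i=\zeta_i-\int_0^{R_i}(Mw)_i(s)\,ds.
\end{gather*}
For $\operatorname{Re}t\geq0$ and $s\geq0$ we have $|g(s)|\leq\min\{s,1/|t|\}$. Iterating the Volterra equation shows that $J$ is entire and bounded in this half-plane, and that it has the expansion required in Lemma \ref{lem:jost} with $Q_{ij}=\int_0^{\min\{R_i,R_j\}}M_{ij}$.

Now let $t$ be purely imaginary and, as in Sonin's classical argument, consider
\[
\mathcal E(r):=|v'|^2+|t|^2|v|^2+\langle v,Mv\rangle.
\]
Away from the points $R_i$, each component either solves its equation or vanishes identically, so $\mathcal E'=\langle v,M'v\rangle\geq0$. As $r$ increases through $R_i$, the $i$-th component causes $\mathcal E$ to drop by $|\zeta_i|^2$. Since $\mathcal E=0$ for large $r$, we obtain $\mathcal E(0)\leq|\zeta|^2$. The function $\operatorname{Im}\langle v,v'\rangle$ is continuous and piecewise constant, hence zero. Therefore $|J(t)\zeta|^2=\mathcal E(0)\leq|\zeta|^2$, and Lemma \ref{lem:jost} applies.
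\end{proof}

\subsection{A monotone majorant on the sphere}

Let $d\geq3$, $n=d-1$ and $p=n/2$. The operator $\mathcal B:=-\Delta_{\Sp^n}+p(p-1)$ acts on spherical harmonics of degree $l$ as multiplication by
\[
b_l:=(l+p)(l+p-1)\geq0.
\]
We need a monotone majorant of $1-r^{-2}\mathcal B$. The positive part has too large a trace in low dimensions. We do better by treating even and odd harmonics differently, which is possible for functions supported in a hemisphere.

\begin{prop}\label{prop:sphere}
There is a locally Lipschitz, non-decreasing family $M(r)$, $r\in\R$, of self-adjoint, finite-rank, rotation-invariant operators on $L^2(\Sp^n)$, vanishing for $r\leq0$, such that
\begin{equation}\label{eq:major}
\|f\|^2-r^{-2}\langle f,\mathcal Bf\rangle\leq\langle f,M(r)f\rangle
\end{equation}
for all $r>0$ and all smooth $f$ supported in an open hemisphere, and
\begin{equation}\label{eq:traceM}
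\frac14\int_0^R\Tr M(r)\,dr<\frac{R^d}{(d+1)!}=L_{1/2,d}\,\omega_dR^d\qquad\text{for all }R>0.
\end{equation}
\end{prop}

\begin{proof}
Let $\Pi_l$ be the projection onto harmonics of degree $l$. Put $s_0=b_1$ and $M_0=0$. For $j\geq1$ put
\[
s_j:=(j+p)^2-1,\qquad M_j:=\sum_{l<j}\Big(1-\frac{b_l}{b_{j(l)}}\Big)\Pi_l,
\]
where $j(l)\in\{j,j+1\}$ has the parity of $l$. The $s_j$ increase, the $M_j$ are non-decreasing, and $2/s_j=1/b_j+1/b_{j+1}$ for $j\geq1$. Set $M(r)=0$ for $r\leq\sqrt{s_0}$ and $M(\sqrt{s_j})=M_j$, and interpolate affinely in $r^{-2}$.

A function $f$ as in the statement and its antipodal image have disjoint supports. Its even and odd parts therefore each carry half of $\|f\|^2$ and half of $\langle f,\mathcal Bf\rangle$. The odd part gives $\langle f,\mathcal Bf\rangle\geq b_1\|f\|^2$, which is \eqref{eq:major} for $r^2\leq s_0$. For $j\geq1$,
\[
\|f\|^2-s_j^{-1}\langle f,\mathcal Bf\rangle=\sum_{l\geq0}\Big(1-\frac{b_l}{b_{j(l)}}\Big)\|\Pi_lf\|^2\leq\langle f,M_jf\rangle,
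\]
and \eqref{eq:major} follows by interpolation.

For \eqref{eq:traceM} we compare $\Tr M(r)$ with
\[
W(r):=\frac{2r^n}{(p+1)\,n!},\qquad\text{noting that}\quad\frac14\int_0^RW=\frac{R^d}{(d+1)!}.
\]
Since $M=0$ on $(0,\sqrt{s_0})$, it suffices to prove that
\begin{equation}\label{eq:piece}
\int_{\sqrt{s_j}}^R(\Tr M-W)\,dr\leq0\qquad\text{for }j\geq0\text{ and }s_j\leq R^2\leq s_{j+1}.
\end{equation}
Fix $j$, and write $b=b_{j+1}$ and $a_j=\binom{j+n}{n}$. The AM--GM inequality, applied to the $n$ numbers $(j+i)(j+n+1-i)$, gives
\begin{equation}\label{eq:amgm}
n!\,a_j\leq\Big(b-\frac{p^2-1}3\Big)^p\leq b^p\exp\Big(-\frac{p(p^2-1)}{3b}\Big).
\end{equation}
If $j=0$, then $b=p(p+1)$, and for $s_0\leq r^2\leq s_1$ we obtain
\[
\Tr M(r)\leq1-\frac{b_0}{b_2}=\frac{2(2p+1)}{(p+1)(p+2)}\leq\frac{2(p+2)}{3(p+1)}\leq\frac{2e^{(p-1)/3}}{p+1}\leq W(r).
\]

Now let $j\geq1$. With $a_{-1}=a_{-2}=0$, we have $\Tr\Pi_l=a_l-a_{l-2}$ and $l(l-1)a_l=(l+n)(l+n-1)a_{l-2}$. Summing over $l\leq j$ with $l\equiv j\pmod2$, induction in steps of two gives
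\[
\sum\Tr\Pi_l=a_j,\qquad\Sigma_j:=\sum b_l\Tr\Pi_l=\frac p{p+1}a_j(b_{j+1}-p-1).
\]
It follows that $a_{j-1}-\Sigma_{j-1}/b=a_j\big(\frac1{p+1}-\frac pb\big)$. For $s_j\leq r^2\leq s_{j+1}$ and $l\leq j$, the eigenvalue of $M(r)$ in degree $l$ is $1-b_l(2r^{-2}-b^{-1})$ if $l\equiv j$, and $1-b_l/b$ otherwise. Hence
\begin{equation}\label{eq:explicit}
\Tr M(r)=2a_j\Big(1-\frac pb-\frac p{p+1}\cdot\frac{b-p-1}{r^2}\Big).
\end{equation}

Suppose that $d\geq4$. Dividing \eqref{eq:explicit} by $W(r)$ and maximising over $r>0$ gives
\[
\frac{\Tr M(r)}{W(r)}\leq\frac{n!\,a_j}{b^p}\cdot\frac{(1-p/b)^{p+1}}{(1-(p+1)/b)^p}.
\]
The logarithm of the last fraction is
\[
\int_0^{1/b}\frac{p(p+1)u\,du}{(1-pu)(1-(p+1)u)}\leq\frac{p(p+1)}{2b(b-2p-1)}\leq\frac{p(p^2-1)}{3b},
\]
because $p\geq3/2$ and $b-2p-1\geq p^2+p+1>3$. By \eqref{eq:amgm}, $\Tr M\leq W$.

Finally, if $d=3$, then \eqref{eq:explicit} reads $(\Tr M-W)\,dr=(1-y^2)\,dy/(4r^3)$, where $y=r^2-b+1$ starts from $-j-1\leq-2$. Every integral of $1-y^2$ from this starting point is non-positive, and the weight $1/(4r^3)$ is positive and decreasing. The second mean value theorem gives \eqref{eq:piece}.
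\end{proof}

\subsection{Proof of Theorem \ref{thm:riesz}}

Larger $\gamma$ follow from $\gamma=1/2$ by integration in $\alpha$ \cite{AL}. The assertion on cylinders follows from $L_{1/2,d}=\pi L_{0,d+1}$ and
\[
\cN_{\Omega\times(0,a)}(\alpha)\leq\frac a\pi\sum_k(\alpha-\lambda_k(\Omega))_+^{1/2}.
\]
So let $\gamma=1/2$ and, by scaling, $\alpha=1$. The case $d=1$ is a comparison of a sum with an integral. For $d\geq2$ and each $j$ with $\lambda_j(\Omega)<1$, fix $0<t_j<(1-\lambda_j(\Omega))^{1/2}$ and a $j$-dimensional space $V_j\subset C_c^\infty(\Omega)$ such that
\begin{equation}\label{eq:Vj}
\|\nabla u\|^2-\|u\|^2<-t_j^2\|u\|^2,\qquad u\in V_j\setminus\{0\}.
\end{equation}
We shall bound $\sum t_j$ by a number less than $L_{1/2,d}|\Omega|$ which is independent of these choices.

\emph{The case $d\geq3$.} Place the origin on $\partial\Omega$. By convexity, $\Omega=\{r\sigma:0<r<R(\sigma)\}$, where $R(\sigma)=0$ outside an open hemisphere. For $u\in V_j\setminus\{0\}$, put $v(r,\sigma)=r^pu(r\sigma)$. Then
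\[
\|\nabla u\|^2=\int_0^\infty\big(\|\partial_rv\|^2+r^{-2}\langle v,\mathcal Bv\rangle\big)\,dr,
\]
and \eqref{eq:major} gives
\begin{equation}\label{eq:radial}
\int\big(\|\partial_rv\|^2-\langle v,M(r)v\rangle\big)\,dr<-t_j^2\int\|v\|^2\,dr.
\end{equation}
Partition $\Sp^n$ into finitely many cells $S_i$ of positive measure and small diameter, and replace $v(r,\cdot)$ by its average on each cell. If the cells are small enough, then \eqref{eq:radial} persists on each $V_j$. Since the supports are compact in $\Omega$, we may also assume that the average on $S_i$ vanishes for $r\geq R_i:=\inf_{S_i}R(\sigma)$.

Discard the cells with $R_i=0$, and apply Proposition \ref{prop:mono} to the matrix of $M(r)$ in the orthonormal system $|S_i|^{-1/2}\one_{S_i}$. Positivity and rotation invariance give $M_{ii}\leq\Tr(\one_{S_i}M\one_{S_i})=|S_i|\Tr M/|\Sp^n|$. By the min-max principle and \eqref{eq:traceM},
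\[
\sum_jt_j\leq\frac1{4|\Sp^n|}\int_{\Sp^n}\int_0^{R(\sigma)}\Tr M(r)\,dr\,d\sigma<L_{1/2,d}|\Omega|.
\]

\emph{The case $d=2$.} This follows from Theorem \ref{thm:TW}, but we give a short independent proof. Use coordinates $(x,y)$, and let $I_x$ be the section of $\Omega$ at $x$. Let $K$ and $\widetilde K$ be the Fourier multipliers in $y$ with symbols $(1-\eta^2)_+^{1/2}$ and $\operatorname{sgn}(\eta)(\eta^2-1)_+^{1/2}$. The symbols of $K\mp i\widetilde K$ are the boundary values of $\sqrt{1-\eta^2}$ from the upper and lower half-planes. If $f\in C_c^\infty(I)$ for an interval $I$, shifting the contour therefore shows that $|Kf|=|\widetilde Kf|$ outside $I$. Hence
\[
\|f\|^2-\|f'\|^2=\|Kf\|^2-\|\widetilde Kf\|^2\leq\|\one_IKf\|^2.
\]
For $u\in V_j\setminus\{0\}$ and $v=(\partial_x+t_j)u$, inequality \eqref{eq:Vj} now gives $\|v\|<\|\one_\Omega Ku\|=\|\mathcal G(t_j)v\|$, where
\[
\mathcal G(t):=\mathcal C^*(\partial_x+t)^{-1}\mathcal C,\qquad\mathcal C:=K^{1/2}\one_\Omega.
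\]
Replace $\mathcal C$ by $\Pi\mathcal C$, where $\Pi$ is a finite-rank orthogonal projection in the $y$ variable, chosen so that $\|v\|<\|\mathcal G(t_j)v\|$ persists. Then $\mathcal G(t)$ is compact, is continuous in $t>0$, and has norm at most $1/t$. So its $j$-th singular value equals $1$ at some $t_j'>t_j$.

Suppose that $\mathcal G(t)^*\mathcal G(t)v=v$. The functions $w=(\partial_x+t)^{-1}\mathcal Cv$ and $z=(-\partial_x+t)^{-1}\mathcal C\mathcal C^*w$ satisfy $v=\mathcal C^*z$ and the Zakharov--Shabat system \cite{ZS}
\[
w'+tw=Yz,\qquad-z'+tz=Yw,\qquad Y(x):=\Pi K^{1/2}\one_{I_x}K^{1/2}\Pi,
\]
with $w=0$ to the left of $\Omega$ and $z=0$ to the right. Define $J(t)$ by requiring that the solution equal to $(0,e^{tx}\zeta)$ on the left has $z=e^{tx}J(t)\zeta$ on the right. The multiplicity of the singular value $1$ is then at most $\dim\ker J(t)$. The function $\tilde z=e^{-tx}z$ solves
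\[
\tilde z(x)=\zeta-\iint_{x''<x'<x}e^{-2t(x'-x'')}Y(x')Y(x'')\tilde z(x'')\,dx''\,dx',
\]
and $|w|^2+|z|^2$ is constant when $t$ is imaginary. Thus Lemma \ref{lem:jost} applies with $Q=\int Y^2$. In terms of Hilbert--Schmidt norms,
\[
\sum_jt_j\leq\frac14\int\|\one_{I_x}K\one_{I_x}\|_{\mathrm{HS}}^2\,dx<\frac14\int\|K\one_{I_x}\|_{\mathrm{HS}}^2\,dx=\frac{|\Omega|}{6\pi}=L_{1/2,2}|\Omega|.\qquad\qed
\]

\section{Bounding the counting function for large inradius}\label{sec:count}

In this section $d\geq2$, $\Omega\in\O_d$, $R=r(\Omega)$, $P=|\partial\Omega|$ and $\beta=\frac14L_{0,d-1}$. All asymptotic notation refers to $R\to+\infty$ and is uniform in $\Omega$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$. We recall the standard inequalities, see for example \cite[\S1]{FL26},
\begin{equation}\label{eq:convex}
|\Omega|\leq RP\leq d|\Omega|,\qquad R^{d-1}\diam(\Omega)\leq C|\Omega|,\qquad\lambda_1(\Omega)\geq\frac{\pi^2}{4R^2}.
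\end{equation}

\begin{prop}\label{prop:count}
Let $E(s):=L_{0,d}|\Omega|s^d-\cN_\Omega(s^2)$.
\begin{itemize}
\item[(i)] There is $R_0$, depending only on $d$, such that $cP\leq E(1)\leq CP$ if $R\geq R_0$.
\item[(ii)] For each fixed $A\geq1$,
\[
\Big|\frac RA\int_1^{1+A/R}E(s)\,ds-\beta P\Big|\leq CA^{-1/2}P+o(P).
\]
\end{itemize}
\end{prop}

For a fixed smooth domain, Safarov and Filonov \cite{SF} showed how to control the effect of periodic billiard orbits in terms of the boundary term. We need an estimate of this kind which is uniform and requires no smoothness. A wave travelling along a chord of length $\ell$ cannot return before time $2\ell$, and this alone gives $E(1)\geq-o(P)$. The strict gain comes from showing that an oblique wave is not reflected straight back. Our input is the following.

\begin{thm}[{Frank and Larson \cite[Thm.~1.2]{FL25}}]\label{thm:FL1}
For all $\Omega\in\O_d$ and $\alpha>0$,
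\[
\Big|\sum_k(\alpha-\lambda_k(\Omega))_+-L_{1,d}|\Omega|\alpha^{1+\frac d2}+\tfrac14L_{1,d-1}P\alpha^{\frac{d+1}2}\Big|\leq CP\alpha^{\frac{d+1}2}(R\sqrt\alpha)^{-\frac1{11}}.
\]
\end{thm}

\subsection{Chords}

Put $\eps=R^{-1/96}$, and let $\rho(x)$ be the distance from $x\in\Omega$ to $\partial\Omega$. For $(x,\theta)\in\Omega\times\Sp^{d-1}$, the chord through $x$ in direction $\theta$ has endpoints $x_\pm=x\pm\ell_\pm\theta$ and length $\ell=\ell_++\ell_-$. Let $h$ be the maximum of $\rho$ on this chord. Since $\rho$ is concave,
\begin{equation}\label{eq:tent}
\rho(y)\geq\frac h\ell\min_\pm|y-x_\pm|\qquad\text{on the chord}.
\end{equation}
Call the chord \emph{steep} if $h\geq\eps\ell$. Define
\[
T(x,\theta):=\begin{cases}(2-9\eps)\ell&\text{on steep chords},\\ \rho(x)/2&\text{otherwise},\end{cases}
\qquad G:=\{(x,\theta):\rho\geq\eps^{-7},\ T\geq\eps^{-17/2}\}.
\]
Note that $T\leq R^2$ for large $R$. We write $G^c=(\Omega\times\Sp^{d-1})\setminus G$.

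\begin{lemma}\label{lem:chords}
We have $\eps^8|G^c|=o(P)$ and, for $0<\eta\leq1$,
\[
(2\pi)^{-d}\int_G\frac\pi T\,dx\,d\theta\leq\beta P+o(P),\qquad\int_{G\cap\{T<\eta R\}}\frac{dx\,d\theta}T\leq C\eta P+o(P).
\]
\end{lemma}

\begin{proof}
Write $dx\,d\theta=dt\,d\mathfrak m$, where $\mathfrak m$ is the invariant measure on oriented lines. By Cauchy's formula, the lines meeting $\Omega$ have measure $\omega_{d-1}P$. For $s<R$, the set $\{\rho>s\}$ contains a translate of $(1-s/R)\Omega$, so the chords with $h\leq s$ have measure at most $CPs/R$. On steep chords $h\leq T$. Their contribution to $\int T^{-1}$ is thus at most $\omega_{d-1}P/(2-9\eps)$, and their contribution to $\int_{T<s}T^{-1}$ is at most $CPs/R$. Note that $(2\pi)^{-d}\pi\omega_{d-1}/2=\beta$.

On a non-steep chord with $h\geq3$, \eqref{eq:tent} gives $\int_{\rho\geq1}dt/\rho\leq C(\ell/h)\log R$. On its middle third we have $\rho\geq1$, $|\theta\cdot\nabla\rho|\leq3\eps$ by concavity, and $\int dt/\rho\geq\ell/(3h)$. Since $|\nabla\rho|=1$ almost everywhere and the level sets of $\rho$ have area at most $P$,
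\[
\int_{\text{non-steep},\ \rho\geq\eps^{-7}}\frac{dx\,d\theta}T\leq C\log R\int_{\rho\geq1,\ |\theta\cdot\nabla\rho|\leq3\eps}\frac{dx\,d\theta}\rho\leq C\eps P\log^2R.
\]
This proves both integral estimates. With $T_0=\eps^{-17/2}$, it also gives
\[
|G^c|\leq C\eps^{-7}P+CT_0\big(T_0/R+\eps\log^2R\big)P=o(\eps^{-8}P).\qedhere
\]
\end{proof}

\subsection{Wave packets}

Let $H$ be the Dirichlet Laplacian on $\Omega$ and $H_0=-\Delta$ on $\R^d$. Put $U(t)=e^{-it\sqrt H}$ and $U_0(t)=e^{-it\sqrt{H_0}}$. Fix a radial function $\chi\in C_c^\infty(B(0,1))$ with $\|\chi\|=1$. For $(x,\theta)\in G$ and $\xi=\tau\theta$ with $\frac12\leq\tau\leq2$, set
\[
\phi(y):=\eps^{2d}\chi(\eps^4(y-x))e^{i\xi\cdot y}\in C_c^\infty(\Omega).
\]

\begin{lemma}\label{lem:free}
For $|t|\leq T$, the difference $\langle\phi,U(t)\phi\rangle-\langle\phi,U_0(t)\phi\rangle$ is negligible.
\end{lemma}

\begin{proof}
Let $B_t=B(x+t\theta,\eps^{-5}+\eps^2|t|)$ for $|t|\leq R^2$. Up to a negligible error, $\phi$ has frequencies in $B(\xi,\eps^3)$. If $z=|y-x-t\theta|$ exceeds half the radius of $B_t$, then the phase in the Fourier integral for $U_0(t)\phi(y)$ has gradient at least $z/2$ and higher derivatives $O(\eps^{-2}z)$. Each integration by parts gains a factor $O(\eps^{-4}/z)=O(\eps)$. A smooth cut-off thus gives $w_t\in C_c^\infty(B_t)$, with $w_0=\phi$, such that $w_t-U_0(t)\phi$ and its time derivative are negligible in every Sobolev norm. In particular, $w=w_t$ satisfies
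\begin{equation}\label{eq:mono}
\|(-\Delta-\tau^2)^jw\|=O(\eps^{4j})\qquad\text{for every }j\geq0.
\end{equation}

Let $q_j$ be the Taylor polynomial of degree $j-1$ of the square root at $\tau^2$. If $w\in C_c^\infty(\Omega)$ satisfies \eqref{eq:mono}, the spectral theorem shows that $\sqrt Hw$ and $\sqrt{H_0}w$ both lie within $O(\eps^{4j})$ of $q_j(-\Delta)w$. This has two consequences. First, by Duhamel's formula,
\begin{equation}\label{eq:follow}
U(t)\phi-w_t\ \text{ is negligible as long as }B_t\text{ stays inside }\Omega.
\end{equation}
Secondly, by finite speed of propagation for the wave equation with data $(w,-iq_j(-\Delta)w)$, both $U(t)w$ and $U_0(t)w$ are negligible outside the $|t|$-neighbourhood of the support of $w$.

On a non-steep chord, $B_t\subset\Omega$ for $|t|\leq T$, and we are done. On a steep chord put $t_\pm=(\ell_\pm-2\eps\ell)_+$. For $|t|\leq\ell$ the radius of $B_t$ is at most $2\eps^2\ell$. By \eqref{eq:tent} and the concavity of $\rho$, we have $B_t\subset\Omega$ for $-t_-\leq t\leq t_+$. Writing
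\[
\langle\phi,U(t_1+t_2)\phi\rangle=\langle U(-t_1)\phi,U(t_2)\phi\rangle,
\]
we obtain the claim for $0\leq t\leq t_++t_-$. For $t_++t_-\leq t\leq T$, the quantity $\langle\phi,U(t)\phi\rangle$ differs negligibly from $\langle w_{-t_-},U(t-t_+-t_-)w_{t_+}\rangle$. This is negligible, because the two supports are at distance at least $t_++t_--4\eps^2\ell>T-t_+-t_-$. The same holds for $U_0$, and negative times follow by conjugation.
\end{proof}

For $(x,\theta)\in G$ define a positive measure $\mu$ on $[0,\infty)$ by
\[
\mu(f):=\int_{1/2}^2\langle\phi,f(\sqrt H)\phi\rangle\,\tau^{d-1}\,d\tau.
\]
Define $\mu_0$ likewise with $H_0$, and put $D(s):=(\mu-\mu_0)((-\infty,s])$. Since $\chi$ is radial, $\mu_0$ is independent of $(x,\theta)$. Averaging over $\theta$ shows that $\mu_0$ has a bounded density, which differs negligibly from $s^{d-1}$ on $[\frac34,\frac32]$.

By Lemma \ref{lem:free}, $\hat\mu-\hat\mu_0$ is negligible on $[-T,T]$. It is also $O(|t|)$, so $\int_{-T}^T|\hat\mu-\hat\mu_0|\,dt/|t|$ is negligible. Hence, for any fixed $f$ whose derivative is integrable with Fourier transform supported in $[-1,1]$,
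\begin{equation}\label{eq:band}
(\mu-\mu_0)\big(f(T_1(\,\cdot-s))\big)\ \text{ is negligible for }s\in\R\text{ and }0<T_1\leq T.
\end{equation}

\begin{lemma}\label{lem:formula}
Uniformly for $|s-1|\leq\eps^8$,
\[
E(s)=\beta P-(2\pi)^{-d}\int_GD(s)\,dx\,d\theta+o(P).
\]
\end{lemma}

\begin{proof}
For bounded $F$ of compact support, put
\begin{align*}
\Lambda(F)&:=\Tr F(\sqrt H)-(2\pi)^{-d}\int_G\mu(F)\,dx\,d\theta,\\
\Lambda_0(F)&:=(2\pi)^{-d}\Big(|\Omega|\int_{\R^d}F(|\xi|)\,d\xi-|G|\,\mu_0(F)\Big).
\end{align*}
As $(x,\xi)$ ranges over $\R^{2d}$, the packets $\phi$ resolve the identity with respect to $(2\pi)^{-d}dx\,d\xi$. So $\Lambda$ is a positive functional.

Let $\delta=\eps^8=R^{-1/12}$. Choose smooth functions $F_-\leq\one_{[0,s]}\leq F_+$ on $[0,\infty)$ which agree outside $[s-\delta,s+\delta]$ and have $j$-th derivatives $O(\delta^{-j})$. Integrating Theorem \ref{thm:FL1} against $\frac{d^2}{d\alpha^2}F_\pm(\sqrt\alpha)$ gives
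\[
\Tr F_\pm(\sqrt H)=\frac{|\Omega|}{(2\pi)^d}\int F_\pm(|\xi|)\,d\xi-\beta P+O\big((\delta+\delta^{-1}R^{-1/11})P\big).
\]
Since $\delta T\geq\eps^{-1/2}$, the Fourier transforms of the even extensions of $F_\pm$ have negligible $L^1$ norm outside $[-T,T]$. So $(\mu-\mu_0)(F_\pm)$ is negligible. As $|G|\leq CRP$, we obtain $\Lambda(F_\pm)=\Lambda_0(F_\pm)-\beta P+o(P)$. Moreover, by Lemma \ref{lem:chords},
\[
|\Lambda_0(F_\pm-\one_{[0,s]})|\leq C\delta|G^c|+o(P)=o(P).
\]
Positivity of $\Lambda$ now gives $\Lambda(\one_{[0,s]})=\Lambda_0(\one_{[0,s]})-\beta P+o(P)$, which is the claim.
\end{proof}

To estimate $D$ we use Beurling's majorant, see \cite{Vaa}. Define $Z(0)=0$ and, for $y>0$,
\begin{align*}
Z(2\pi y)&=\frac{\sin^2\pi y}{\pi^2}\Big(\sum_{j\geq0}\frac1{(y+j)^2}-\frac1y\Big),\\
Z(-2\pi y)&=\frac{\sin^2\pi y}{\pi^2}\Big(\frac1y-\sum_{j\geq1}\frac1{(y+j)^2}\Big).
\end{align*}
Then $S:=\one_{(-\infty,0]}+Z$ is entire of exponential type $1$ and $\int Z=\pi$. The formulae show that $S'\in L^1$ and
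\begin{equation}\label{eq:Z}
c\,\frac{\sin^2(u/2)}{1+u^2}\leq Z(u)\leq\frac C{1+u^2}.
\end{equation}
Applying \eqref{eq:band} to the majorant $S(u)$ and the minorant $1-S(-u)$ yields
\begin{equation}\label{eq:D}
\sup_s|D(s)|\leq\frac CT,\qquad D(1)\leq\frac{\pi+o(1)}T-\mu\big(Z(T(\,\cdot-1))\big).
\end{equation}

\subsection{Oblique reflections}

\begin{lemma}\label{lem:reflect}
For large $R$, there is a set $G_1\subset G$ with $|G_1|\geq cRP$ on which $\mu\big(Z(T(\,\cdot-1))\big)\geq c/R$.
\end{lemma}

\begin{proof}
\emph{Choice of chords.} Let $\Gamma\subset\partial\Omega$ consist of the points touched by a ball of radius $R/2$ contained in $\Omega$. The nearest-point projection onto $\{\rho\geq R/2\}$ is $1$-Lipschitz and maps $\Gamma$ onto the boundary of this set. So $|\Gamma|\geq2^{1-d}P$, as in \cite{McM}.

Let $\mathbf n_0$ be the outer normal at $x_+$, so that $d\mathfrak m=\theta\cdot\mathbf n_0\,dx_+\,d\theta$. The chords with $x_+\in\Gamma$ and $\pi/4\leq\angle(\theta,\mathbf n_0)\leq\pi/3$ have measure at least $cP$. They cross the touching ball, so $\ell\geq R/2$ and $h\geq R/15$. As $\int\ell\,d\mathfrak m\leq CRP$, at least half of them have $\ell\leq CR$. Let $G_1$ consist of the middle thirds of the latter chords. For large $R$ these chords are steep, $G_1\subset G$, and $R/2\leq T\leq CR$.

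\emph{Reduction to a beam.} Fix $\kappa=10^{-5}$ and $g\in C_c^\infty(-1,1)$ with $\int g=1$, and put
\[
\Psi:=\hat g\big(\kappa R(\sqrt H-1)\big)\phi=\int g(t)e^{i\kappa Rt}U(\kappa Rt)\phi\,dt.
\]
By \eqref{eq:Z}, $Z(Tu)\geq c|\hat g(\kappa Ru)|^2|1-e^{-iTu}|^2$. Hence
\[
\big\langle\phi,Z(T(\sqrt H-1))\phi\big\rangle\geq c\big(\|\Psi\|^2-|\langle\Psi,U(T)\Psi\rangle|\big).
\]
By \eqref{eq:band}, $\int_{1/2}^2\|\Psi\|^2\tau^{d-1}d\tau\geq c/R$. It is therefore enough to prove that
\begin{equation}\label{eq:noreturn}
|\langle\Psi,U(T)\Psi\rangle|\leq(1-c)\|\Psi\|^2\qquad\text{whenever }\|\Psi\|\geq1/R.
\end{equation}

With $w_t$ and $t_\pm$ as in the proof of Lemma \ref{lem:free}, put
\[
s_\pm:=\pm(t_\pm-\kappa R),\qquad\Psi_\pm:=\int g(t)e^{i\kappa Rt}w_{s_\pm+\kappa Rt}\,dt.
\]
These functions are supported in $\Omega\cap B(x_\pm,3\kappa R)$ and satisfy \eqref{eq:mono}. By \eqref{eq:follow}, they differ negligibly from $U(s_\pm)\Psi$. Their frequencies lie in $B(\xi,\eps^3)$ up to negligible errors, so
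\begin{equation}\label{eq:freq}
\|(\nabla-i\xi)\Psi_\pm\|+\|(\sqrt H-\tau)\Psi_\pm\|=o(\|\Psi\|).
\end{equation}
Also $\langle\Psi,U(T)\Psi\rangle$ differs negligibly from $\langle\Psi_-,U(T')\Psi_+\rangle$, where
\[
R/3\leq T':=T-s_++s_-\leq\ell+2\kappa R.
\]

\emph{Motion of the centre of energy.} Let $u$ solve the Dirichlet wave equation with data $(\Psi_+,-iq_j(-\Delta)\Psi_+)$. For a large fixed $j$, the function $u(t)-U(t)\Psi_+$ has energy norm $O(R^{-4})$. Moreover, $u(t)$ is supported in $B(x_+,3\kappa R+t)$. By \eqref{eq:freq}, its energy is $\mathcal E=(\tau^2+o(1))\|\Psi\|^2$. Put
\[
X(t):=\frac1{2\mathcal E}\int_\Omega y\,(|u_t|^2+|\nabla u|^2)\,dy.
\]
Since $\Omega$ is convex, $u(t)\in H^2(\Omega)$ \cite[Thm.~3.2.1.2]{Gri}. Integration by parts and Rellich's identity give
\[
X'=-\frac1{\mathcal E}\operatorname{Re}\int_\Omega\overline{u_t}\,\nabla u,\qquad X''=-\frac1{2\mathcal E}\int_{\partial\Omega}|\partial_{\mathbf n}u|^2\,\mathbf n.
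\]
Thus $|X'|\leq1$, and $X'(0)=\theta+o(1)$ by \eqref{eq:freq}.

If $\mathbf n$ is an outer normal at $y\in\partial\Omega$, the touching ball at $x_+$ gives $\frac R2(1-\mathbf n\cdot\mathbf n_0)\leq|y-x_+|$. So $\angle(\mathbf n,\mathbf n_0)<\pi/6$ when $|y-x_+|\leq R/20$. Choose a unit vector $\mathbf e$ with $\angle(\mathbf e,\mathbf n_0)=2\pi/3$ and $\angle(\mathbf e,\theta)\leq5\pi/12$. Then $\mathbf e\cdot\theta>1/4$, and $\mathbf e\cdot\mathbf n\leq0$ for all these normals. For $0\leq t\leq R/40$ it follows that $\mathbf e\cdot X''\geq0$. On this interval we therefore have $\mathbf e\cdot X'\geq0$, and so $\theta\cdot X'\geq-\sqrt{15}/4>-31/32$. Consequently,
\[
\theta\cdot(X(T')-x_-)\geq\ell-3\kappa R-T'+\frac R{1280}\geq\Big(\frac1{1280}-5\kappa\Big)R.
\]
Let $\eta$ be the proportion of the energy lying outside $B(x_-,3\kappa R)$ at time $T'$. The left-hand side is at most $3\kappa R+C\eta R$, so $\eta\geq c$.

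Finally, consider the energy pairing
\[
\tfrac12\langle\nabla\Psi_-,\nabla u(T')\rangle+\tfrac12\langle-i\tau\Psi_-,u_t(T')\rangle.
\]
By \eqref{eq:freq}, it equals $\tau^2\langle\Psi_-,U(T')\Psi_+\rangle+o(\|\Psi\|^2)$. By the Cauchy--Schwarz inequality on $B(x_-,3\kappa R)$, its modulus is at most $(\sqrt{1-\eta}+o(1))\tau^2\|\Psi\|^2$. This proves \eqref{eq:noreturn}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
By \eqref{eq:D} and Lemmas \ref{lem:chords} and \ref{lem:reflect},
\[
-CP\leq(2\pi)^{-d}\int_GD(1)\,dx\,d\theta\leq(\beta-c)P+o(P).
\]
Part (i) follows from Lemma \ref{lem:formula}.

For (ii), fix an even Schwartz function $\psi$ with $\int\psi=1$ and $\hat\psi$ supported in $[-1,1]$, and put $\psi_T=T\psi(T\,\cdot)$. By \eqref{eq:band}, $D*\psi_T$ is negligible. For $I=[1,1+A/R]$ we have $\|\one_I-\one_I*\psi_T\|_{L^1}\leq C/T$, so \eqref{eq:D} gives
\[
\Big|\frac RA\int_ID(s)\,ds\Big|\leq\frac CT\min\Big\{1,\frac R{AT}\Big\}.
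\]
Integrate over $G$, splitting at $T=A^{-1/2}R$, and apply Lemmas \ref{lem:chords} and \ref{lem:formula}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:opt}}\label{sec:proofs}

Theorem \ref{thm:riesz} enters through the following description of collapsing convex domains.

\begin{thm}[{Frank and Larson \cite[Thm.~1.8]{FL26}}]\label{thm:FL2}
Let $\Omega_j\in\O_d$ and $\alpha_j>0$. Suppose that $r(\Omega_j)\sqrt{\alpha_j}$ is bounded above and away from zero, that $|\Omega_j|\alpha_j^{d/2}\to+\infty$, and that the limit below exists. Then there are $1\leq n\leq d-1$ and $\Omega_*\in\O_d$ such that
\[
\lim_{j\to+\infty}\frac{\#\{k:\lambda_k(\Omega_j)<\alpha_j\}}{L_{0,d}|\Omega_j|\alpha_j^{d/2}}=\frac1{L_{\frac{d-n}2,n}|\Omega_*|}\int\sum_k\big(1-\lambda_k(\Omega_*(y))\big)_+^{\frac{d-n}2}\,dy,
\]
where the integral runs over those $y\in\R^{d-n}$ for which $\Omega_*(y):=\{x\in\R^n:(x,y)\in\Omega_*\}$ is non-empty.
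\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Inequality \eqref{eq:main} is scale invariant, so assume that $\lambda_k(\Omega)=1$. Then $r(\Omega)\geq\pi/2$ by \eqref{eq:convex}. We claim that
\begin{equation}\label{eq:claim}
k\leq L_{0,d}|\Omega|\Big(1-c\frac{|\partial\Omega|}{|\Omega|}\Big)
\end{equation}
once $k$ exceeds a constant depending only on $d$. Taking $d$-th roots and using $(1-u)^{1/d}\leq1-u/d$ then gives \eqref{eq:main}.

If $r(\Omega)\geq R_0$, then \eqref{eq:claim} follows from Proposition \ref{prop:count}(i), since $k\leq\cN_\Omega(1)$. In the remaining case it suffices to show that $k\leq(1-c)L_{0,d}|\Omega|$ for large $k$, because $|\partial\Omega|/|\Omega|\leq2d/\pi$. If this failed, there would be $k_j\to+\infty$ and $\Omega_j\in\O_d$ with
\[
\lambda_{k_j}(\Omega_j)=1,\qquad\pi/2\leq r(\Omega_j)\leq R_0,\qquad k_j>(1-1/j)L_{0,d}|\Omega_j|.
\]
Theorem \ref{thm:riesz} gives $\cN_{\Omega_j}(2)\leq C|\Omega_j|$. So $|\Omega_j|\to+\infty$ and, along a subsequence, Theorem \ref{thm:FL2} applies with $\alpha_j=1+1/j$ and a limit which is at least $1$. But the sections $\Omega_*(y)$ are convex and $(d-n)/2\geq1/2$. The strict inequality in Theorem \ref{thm:riesz} and Fubini's theorem show that the limit is less than $1$, a contradiction.

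For the last assertion, \eqref{eq:convex} gives
\[
|\Omega|^{1/d}\sqrt{\lambda_1(\Omega)}\geq c\big(\diam(\Omega)/r(\Omega)\big)^{1/d}.
\]
If $D_d$ is large enough, the right-hand side exceeds $\nu_{k_d}$, which covers the indices $k<k_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
Minimisers exist by \eqref{eq:convex}, Blaschke's selection theorem and the continuity of Dirichlet eigenvalues on $\O_d$. Counting lattice points shows that the unit cube has $\sqrt{\lambda_j}\leq\nu_j+\pi\sqrt d$ for all $j$. Comparing with \eqref{eq:main}, any minimiser $\Omega^*$ with $k\geq k_d$ has $c_d|\partial\Omega^*|\leq\pi\sqrt d$. By \eqref{eq:convex}, its inradius is bounded below and its diameter is bounded above. Since also $|\partial\Omega^*|\geq1$, part (i) follows.

For (ii), let $\Omega$ range over convex domains of unit volume and perimeter at most $C$. After scaling, Proposition \ref{prop:count} gives $0\leq E(s)\leq Cs^{d-1}$ for large $s$. It also shows that the mean of $E(s)s^{1-d}$ over any interval of length $A/r(\Omega)$ is $\beta|\partial\Omega|+O(A^{-1/2})+o(1)$ as the interval tends to infinity. With $\Theta(y):=\min\{(k+m-y)_+,m+1\}$,
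\[
\sum_{j=k}^{k+m}\lambda_j(\Omega)=\int_0^\infty2s\,\Theta(\cN_\Omega(s^2))\,ds.
\]
Let $I_k$ be the same integral with $L_{0,d}s^d$ in place of $\cN_\Omega(s^2)$. It does not depend on $\Omega$. For large $k$, the difference of the two integrands vanishes outside $[\nu_{k-1},\nu_{k+m}+C]$, equals $2sE(s)$ on $[\nu_{k-1}+C,\nu_{k+m}]$, and is $O(s^d)$ elsewhere. The hypothesis on $m_k$ gives $\nu_{k+m}-\nu_{k-1}\to+\infty$. As $A$ is arbitrary, we conclude that, uniformly in $\Omega$,
\[
\sum_{j=k}^{k+m}\lambda_j(\Omega)=I_k+\big(\beta|\partial\Omega|+o(1)\big)\int_{\nu_{k-1}}^{\nu_{k+m}}2s^d\,ds\qquad\text{as }k\to+\infty.
\]
Comparing minimisers $\Omega_k^*$ with the ball $B$ of unit volume gives $|\partial\Omega_k^*|\leq|\partial B|+o(1)$. By (i), the sequence is precompact up to translations, and the isoperimetric inequality forces every accumulation point to be a ball.
\end{proof}

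\appendix
\section{An open question}\label{sec:app}

Theorem \ref{thm:opt}(i) shows that minimisers of a single eigenvalue have non-degenerate accumulation points, but it does not identify them. Among rectangles of unit area, minimisers converge to the square \cite{AF}.

\begin{question}
Does the conclusion of Theorem \ref{thm:opt}(ii) hold for $m=0$?
\end{question}

By Lemma \ref{lem:formula}, a positive answer would follow from $\int_GD(1)\,dx\,d\theta=o(P)$. Lemma \ref{lem:reflect} only limits the return of waves after two reflections. One expects the stronger estimate to require that the periodic billiard orbits of an arbitrary convex body have measure zero.

\end{document}
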